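\documentclass[10pt,a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\sgn}{sgn}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\hW}{\widehat W}

\begin{document}

\title{Global Attractors for \(T^2\)-Symmetric Expanding Spacetimes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the expanding direction asymptotics of every \(T^2\)-symmetric vacuum Einstein Flow on \(T^3\) which is neither Gowdy nor pseudo-homogeneous.
No smallness or polarisation condition is imposed.
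Berger, Isenberg and Layne treated data which are close to the asymptotic regime and for which a conserved quantity \(B\) vanishes.
We show that their attractor attracts all of these flows with \(B=0\), and that all of those with \(B\neq0\) converge to a second attractor, previously seen only numerically.
The rate of convergence is optimal.
We deduce that every non-Gowdy \(T^2\)-symmetric vacuum spacetime on \(T^3\) is future causally geodesically complete.
The proof rests on a monotone energy which is invariant under rescaling.
\end{abstract}

\maketitle

\section{Introduction}

The conjectured long time behavior of expanding vacuum spacetimes with closed Cauchy surfaces \cite{And,FM} has been tested against arbitrary initial data in very few inhomogeneous classes.
On \(T^3\), the Gowdy spacetimes are understood through the work of Ringstr\"om \cite{R04}.
They form a proper subclass of the \emph{\(T^2\)-symmetric} spacetimes, which are those with an isometric action of \(T^2\) by spacelike orbits.
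Outside the Gowdy class, rates of expansion have been known only for essentially homogeneous solutions and for special solutions which start near their asymptotic regime \cite{R15,LS,BIL}.
Does every other solution eventually reach such a regime?
What is the regime of a generic solution?
Are these spacetimes future complete?

We answer all three questions.
The main theorem of Berger, Isenberg and Layne \cite{BIL} has two hypotheses: a smallness condition, and the vanishing of a conserved quantity \(B\).
We remove both.

By \cite{BCIM}, the maximal development of smooth non-Gowdy \(T^2\)-symmetric vacuum data on \(T^3\) is foliated by Cauchy surfaces on which the orbits have constant area, and this area takes all sufficiently large values.
In the notation of \cite{BIL,BILnum}, the metric in the expanding direction is
\begin{equation}\label{metric}
g=e^{\widehat l-V+4\tau}\left(-d\tau^2+e^{2(\rho-\tau)}d\theta^2\right)+e^V\left[dx+Q\,dy+(G+QH)\,d\theta\right]^2+e^{-V+2\tau}\left[dy+H\,d\theta\right]^2 ,
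\end{equation}
where all coefficients are smooth functions of \((\tau,\theta)\in[\tau_0,\infty)\times S^1\) and \(S^1=\mathbb R/\mathbb Z\).
The Killing fields \(\partial_x,\partial_y\) are chosen so that the first twist constant vanishes.
The second is denoted by \(K\), and \emph{non-Gowdy} means \(K\ne0\).
With \(l:=\widehat l+\log(K^2/2)\), the vacuum equations are
\begin{align}
\partial_\tau\left(e^\rho V_\tau\right)&=\partial_\theta\left(e^{2\tau-\rho}V_\theta\right)+e^{2(V-\tau)+\rho}\left(Q_\tau^2-e^{2(\tau-\rho)}Q_\theta^2\right),\label{V eq}\\
\partial_\tau\left(e^{\rho+2(V-\tau)}Q_\tau\right)&=\partial_\theta\left(e^{2V-\rho}Q_\theta\right),\label{Q eq}\\
l_\tau+e^l+2&=J:=\tfrac12\left[V_\tau^2+e^{2(\tau-\rho)}V_\theta^2+e^{2(V-\tau)}\left(Q_\tau^2+e^{2(\tau-\rho)}Q_\theta^2\right)\right],\label{l eq}\\
\rho_\tau&=e^l,\label{rho eq}\\
l_\theta&=V_\theta V_\tau+e^{2(V-\tau)}Q_\theta Q_\tau,\label{constraint}\\
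H_\tau&=Ke^{\rho+\widehat l},\qquad G_\tau=-QH_\tau.\label{twist eq}
\end{align}
Throughout, a \emph{solution} is a smooth solution of this system on \([\tau_0,\infty)\times S^1\) with \(K\neq0\).
Each solution has the conserved quantities
\[
A:=\int_{S^1}e^\rho\left(V_\tau-e^{2(V-\tau)}Q_\tau Q\right)d\theta,\qquad B:=\int_{S^1}e^{\rho+2(V-\tau)}Q_\tau\,d\theta .
\]
It is \emph{polarised} if \(Q\equiv0\), and \emph{pseudo-homogeneous} (PH) if \(V,Q,l\) do not depend on \(\theta\).
Polarised solutions have \(B=0\), while generic solutions have \(B\ne0\).

The PH solutions obey ordinary differential equations and were analyzed in \cite{R15}.
Ringstr\"om proved there that \(\Pi:=\int_{S^1}e^\rho\,d\theta\) is unbounded for every non-PH solution.
That theorem holds for arbitrary data, but it gives no rate.
LeFloch and Smulevici \cite{LS} found an open set of polarised solutions on which \(\Pi\) grows like \(e^{\tau/2}\) and \(e^l\to\frac12\), and proved future geodesic completeness for these.
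Partial asymptotics for small polarised data were obtained independently in \cite{R15}.
In \cite{BIL} the asymptotics of \(\Pi\), of \(l\) and of the energy were extended to small data with \(B=0\).
For \(B\ne0\), the simulations of \cite{BIL,BILnum} point to a different attractor, on which \(V\) grows like \(\tau/2\) and the two polarisations keep exchanging energy.
A possible strategy for that case is outlined in \cite{BILnum}, and the problem is left open there.
The recent work \cite{LL} concerns existence and stability at low regularity, which is a different question.

Our main result is Theorem \ref{main}.
It states that for \emph{every} non-PH solution, \(e^{-\tau/2}\Pi\) has a positive limit and
\[
\renewcommand{\arraystretch}{1.4}
\begin{array}{c|c|c|c}
 & e^l & V & e^{V-\tau}Q\\\hline
B=0&\frac12+O(e^{-\tau/4})&V_\infty+O(e^{-\tau/2})&O(e^{-\tau/2})\\
B\ne0&\frac12+O(e^{-\tau/4})&\frac\tau2+V_\infty+O(e^{-\tau/4})&\sgn B+O(e^{-\tau/4})
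\end{array}
\]
uniformly in \(\theta\).
It also gives the limiting profiles of the gravitational waves.
As in \cite{BIL}, the word ``attractor'' refers to a finite dimensional system for spatial means; the profiles vary from one solution to another.
Proposition \ref{sharp} shows that the exponent \(\frac14\) is optimal.
Theorem \ref{complete} proves future causal geodesic completeness for all solutions, PH or not.
Together with the Gowdy case \cite{R04}, this settles the completeness conjecture of Smulevici \cite[\S10.5]{Smu} for \(T^2\)-symmetric vacuum spacetimes on \(T^3\) with zero cosmological constant.

The proof has three stages.
First, we multiply the usual energy density by the weight \((1+2e^{-l})^{1/4}\).
The result is monotone without any decaying power of \(e^\tau\), and its dissipation is a perfect square.
We have not found this identity in the literature.
With two virial identities, it forces every solution into the high frequency regime.
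Second, in that regime four means satisfy an autonomous system up to integrable errors.
Third, this system has a global Lyapunov function, which takes the place of a bootstrap argument.

Several tools are borrowed.
Correcting an energy by a lower order term is a technique of \cite{CBM,R04}.
The weighted mean, and the idea of comparing means with an ordinary differential equation, come from \cite{LS}, and the role of \(B\) was identified in \cite{BIL}.
Estimating null derivatives along characteristics is standard in this symmetry class \cite{BCIM}, and our Lyapunov function is of the classical Volterra type.
Apart from the global foliation and uniqueness for the Cauchy problem, no earlier result is used in the proofs.

\section{Preliminary Computations}

Put
\[
P:=V-\tau,\qquad z:=e^l,\qquad w:=z+2,\qquad \partial_s:=e^{\tau-\rho}\partial_\theta,\qquad ds:=e^{\rho-\tau}d\theta,\qquad D_\pm:=\partial_\tau\pm\partial_s .
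\]
The derivative \(\partial_\tau\) is taken at fixed \(\theta\), and integrals against \(ds\) are over \(S^1\).
By \eqref{rho eq},
\begin{equation}\label{comm}
\partial_\tau(ds)=(z-1)\,ds,\qquad[\partial_\tau,\partial_s]=(1-z)\partial_s .
\end{equation}
Equations \eqref{V eq}--\eqref{l eq} become
\begin{equation}\label{s eqs}
\begin{aligned}
V_{\tau\tau}+zV_\tau-V_{ss}&=e^{2P}(Q_\tau^2-Q_s^2),\\
Q_{\tau\tau}+zQ_\tau-Q_{ss}&=-2(P_\tau Q_\tau-P_sQ_s),\\
l_\tau&=J-w .
\end{aligned}
\end{equation}
It is convenient to combine the two polarisations into complex functions:
\[
a:=D_+V+ie^PD_+Q,\qquad b:=D_-V+ie^PD_-Q,\qquad p:=\tfrac12(a+b),\qquad q:=\tfrac12(a-b).
\]
For complex functions, the subscripts \(1,2\) denote real and imaginary parts, and a star denotes conjugation.
Define
\[
N:=-\tfrac12\Re(ab)=\tfrac12\left[V_s^2-V_\tau^2+e^{2P}(Q_\tau^2-Q_s^2)\right].
\]
From the definition of \(J\) and from \eqref{constraint},
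\begin{equation}\label{algebra}
J=\tfrac14(|a|^2+|b|^2),\qquad l_s=\tfrac14(|a|^2-|b|^2)=\Re(p^*q),\qquad J^2-l_s^2=\tfrac14|ab|^2 .
\end{equation}
In particular \(|l_s|\le J\) and \(|N|\le J\).

\begin{lem}
Every solution satisfies
\begin{equation}\label{ab eq}
D_-a=F_a:=\left(\tfrac12-z-ib_2\right)a-\tfrac12b^*,\qquad D_+b=F_b:=\left(\tfrac12-z-ia_2\right)b-\tfrac12a^*,
\end{equation}
and
\begin{equation}\label{J eq}
J_\tau=l_{ss}+(1-2z)J+N .
\end{equation}
\end{lem}

\begin{proof}
By \eqref{comm}, \(D_-D_+f=f_{\tau\tau}-f_{ss}+(1-z)f_s\). So \eqref{s eqs} gives
\[
D_-D_+V=-zD_+V+V_s+a_2b_2,\qquad D_-D_+Q=-zD_+Q+Q_s-D_+P\,D_-Q-D_-P\,D_+Q .
\]
Since \(V_s=q_1\), \(e^PQ_s=q_2\) and \(D_+P=a_1-1\), we obtain
\[
D_-a_1=(\tfrac12-z)a_1-\tfrac12b_1+a_2b_2,\qquad D_-a_2=(\tfrac12-z)a_2+\tfrac12b_2-a_1b_2 .
\]
This is the equation for \(a\). Reversing \(\theta\) gives the one for \(b\).
It follows that \(D_-|a|^2=(1-2z)|a|^2+2N\) and \(D_+|b|^2=(1-2z)|b|^2+2N\).
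Their sum is \eqref{J eq}.
\end{proof}

\begin{defn}[Length and mean]
Let \(L:=\int ds=e^{-\tau}\Pi\), and for a function \(f\) on \(S^1\) let
\[
\av f:=L^{-1}\int f\,ds,\qquad\tilde f:=f-\av f,\qquad\|f\|_r:=\av{|f|^r}^{1/r}.
\]
Write \(Z:=\av z\) and \(j:=\av J\).
\end{defn}

This is the mean of \cite{LS}; the mean of \cite{BIL} uses \(d\theta\).
From \eqref{comm} and \eqref{s eqs},
\begin{equation}\label{mean eqs}
\partial_\tau\av f=\av{f_\tau}+\av{\tilde z\tilde f},\qquad L_\tau=(Z-1)L,\qquad(LZ)_\tau=\int zJ\,ds-3LZ .
\end{equation}
For real \(f\) we have \(\osc f:=\max f-\min f\le L\|f_s\|_1\). In particular
\begin{equation}\label{osc}
\osc l\le Lj,\qquad\osc V\le L(2j)^{1/2}.
\end{equation}

\section{A Monotone Energy}

Define
\[
\mathcal F:=\int(J+w)\,ds=L(j+Z+2),\qquad\mathcal M:=\int\gamma\,(J+w)\,ds,\qquad\gamma:=\left(1+2e^{-l}\right)^{1/4}.
\]
Up to lower order terms, \(e^{-\tau}\mathcal F\) is the nonincreasing energy used in \cite{BCIM,R15,LS}.
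Its monotonicity allows \(\mathcal F\) to grow exponentially.
The weight \(\gamma>1\) removes this loss.

\begin{prop}\label{monotone}
For every solution, \(\mathcal F_\tau=\int(N-w)\,ds\) and
\begin{equation}\label{M eq}
\mathcal M_\tau=-\mathcal D,\qquad\mathcal D:=\int\frac{\gamma}{2w}\left|\tfrac12ab+w\right|^2ds\ \ge\ \int\frac{(N-w)^2}{2w}\,ds .
\end{equation}
\end{prop}

\begin{proof}
We have \(w_\tau=z(J-w)\). Together with \eqref{comm} and \eqref{J eq}, this gives
\[
\partial_\tau\big[(J+w)\,ds\big]=(l_{ss}+N-w)\,ds ,
\]
which proves the first claim.
Regard \(\gamma\) as a function of \(l\). Then \(\gamma=-2w\gamma'\).
Using \(l_\tau=J-w\), an integration by parts and \eqref{algebra}, we find
\begin{align*}
\mathcal M_\tau&=\int\left[\gamma'\,(J^2-w^2)-\gamma'\,l_s^2+\gamma\,(N-w)\right]ds\\
&=\int\gamma'\left[\tfrac14|ab|^2-2wN+w^2\right]ds=\int\gamma'\left|\tfrac12ab+w\right|^2ds .
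\end{align*}
Finally, the real part of \(\frac12ab+w\) is \(w-N\).
\end{proof}

The dissipation is small only if \(N\) is close to \(w\).
The next proof shows that this cannot persist on a circle.
Set
\[
R:=(1+j)^{1/2},\qquad\epsilon:=L(1+Z)R^2 .
\]

\begin{prop}\label{integrable}
For every solution, \(\int_{\tau_0}^\infty\epsilon\,d\tau<\infty\), and \(\mathcal F\to0\) as \(\tau\to\infty\).
\end{prop}

\begin{proof}
In this proof \(C\) denotes positive constants depending only on \(\mathcal M(\tau_0)\).
By Proposition \ref{monotone}, the quantities \(L\), \(Lj\) and \(LZ\) are at most \(C\).
By \eqref{osc}, so are \(\osc l\) and \(\osc V\).
Fix \(T>\tau_0\), write \(\iint\) for the integral against \(ds\,d\tau\) over \([\tau_0,T]\times S^1\), and let \(I:=\iint w\).
By \eqref{M eq} and the Cauchy--Schwarz inequality,
\begin{equation}\label{step0}
\iint|N-w|\le CI^{1/2}.
\end{equation}

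\emph{The first virial identity.}
We have
\begin{equation}\label{virial1}
\partial_\tau\int l\,ds=\int\left[J-w+(z-1)l\right]ds .
\end{equation}
If \(l\ge0\) then \(l\le z\), and if \(l<0\) then \(-l\le4z^{-1/4}\le4\gamma\).
Hence \(\int|l|\,ds\le2\mathcal M\le C\).
Moreover \(J\ge N\), and \((z-1)\log z\ge(z-1)^2/w\) for all \(z>0\).
Integrating \eqref{virial1} and using \eqref{step0}, we obtain \(\iint(z-1)^2/w\le C+CI^{1/2}\).
Therefore
\begin{equation}\label{step1}
\iint|z-1|\le CI^{1/2}\left(1+I^{1/2}\right)^{1/2}.
\end{equation}

\emph{The second virial identity.}
Equation \eqref{V eq} and an integration by parts give
\[
\partial_\tau\int_{S^1}e^{\rho-V}V_\tau\,d\theta=2\int_{S^1}e^{\rho-V}N\,d\theta .
\]
Let \(\psi:=e^{-V}/\av{e^{-V}}\) and \(v:=\av{\psi V_\tau}\).
The logarithmic derivative of \(\int e^{\rho-V}d\theta\) is \(\av{\psi z}-v\), so \(v_\tau=2\av{\psi N}+v^2-v\av{\psi z}\).
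Since \(L_\tau=(Z-1)L\) and \(\av\psi=1\), it follows that
\begin{equation}\label{virial2}
(Lv)_\tau=2\int\psi N\,ds+L(v^2-v)+v\int(1-\psi)(z-1)\,ds .
\end{equation}
By \eqref{osc} we have \(C^{-1}\le\psi\le C\), \(|1-\psi|\le CLj^{1/2}\) and \(|v|\le Cj^{1/2}\).
Thus \(|Lv|\le C\) and \(|v(1-\psi)|\le C\).
Also \(v^2-v\ge-\frac14\), and
\[
2\int\psi w\,ds-\tfrac14L=\tfrac{15}4L+2\int\psi z\,ds\ge C^{-1}\int w\,ds .
\]
Write \(N=w+(N-w)\) in \eqref{virial2} and integrate in time.
By \eqref{step0} and \eqref{step1},
\[
I\le C+C\iint|N-w|+C\iint|z-1|\le C\left(1+I^{3/4}\right).
\]
Hence \(I\le C\), uniformly in \(T\).

\emph{Conclusion.}
We have shown that \(L\) and \(LZ\) are integrable in time.
Since \((z-1)l\ge0\), identity \eqref{virial1} gives \(\iint J\le C\).
The last identity in \eqref{mean eqs} gives \(\iint zJ\le C\).
As \(LZj\le e^{\osc l}\int zJ\,ds\), all four terms of \(\epsilon=L+LZ+Lj+LZj\) are integrable.
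So is \(\mathcal F\).
Finally \(\mathcal F_\tau\le\mathcal F\), so that \(\mathcal F(\tau)\le e\int_{\tau-1}^\tau\mathcal F\to0\).
\end{proof}

\section{Corrections and Their Bounds}\label{corrections}

In this section and the next, we work at times when \(\mathcal F\le\delta_0\), where \(\delta_0\in(0,1)\) is a small universal constant.
The constants implied by \(\lesssim\) and \(O(\cdot)\) are universal in these two sections.
We assume no bound on \(j\) or \(Z\), and use only
\[
LR^2\le\delta_0,\qquad R\ge1 .
\]
Define the \emph{wave energy}
\[
W:=\tfrac14\av{|\tilde a|^2+|\tilde b|^2},\qquad\text{so that}\qquad j=W+\tfrac12|\av p|^2+\tfrac12|\av q|^2,\qquad W\le R^2 .
\]
A solution may come close to the PH class, where \(W\) is much smaller than \(j\).
For this reason the errors in the evolution of \(W\) must be estimated relative to \(W\) itself.

\begin{lem}\label{basic}
The following estimates hold:
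\begin{gather}
\|\tilde V\|_\infty+\|e^{\av P}\tilde Q\|_\infty\lesssim LW^{1/2},\qquad|\av q|\lesssim LW,\label{VQ osc}\\
\|\tilde l\|_\infty+Z^{-1}\|\tilde z\|_\infty\lesssim LRW^{1/2},\label{z osc}\\
\|\tilde F_a\|_1+\|\tilde F_b\|_1\lesssim(Z+R)W^{1/2},\qquad|\partial_\tau\av a|+|\partial_\tau\av b|\lesssim(Z+R)R .\label{F osc}
\end{gather}
In particular \(\|\tilde V\|_\infty\lesssim1\), \(\|z\|_\infty\lesssim Z\) and \(\|\tilde z\|_\infty\lesssim\epsilon\).
\end{lem}

\begin{proof}
We have \(\|\tilde q\|_2^2\le2W\).
Since \(q_1=V_s\) has mean zero, \(\|\tilde V\|_\infty\lesssim LW^{1/2}\lesssim1\).
Since \(e^{-\tilde V}q_2=e^{\av P}Q_s\) has mean zero,
\[
\av{q_2}\av{e^{-\tilde V}}=-\av{(e^{-\tilde V}-1)\tilde q_2}=O(LW).
\]
Thus \(|\av q|\lesssim LW\) and \(\|q\|_2\lesssim W^{1/2}\), and the bound on \(\tilde Q\) follows.
By \eqref{algebra}, \(\osc l\le L\|p\|_2\|q\|_2\lesssim LRW^{1/2}\lesssim1\), which gives \eqref{z osc}.

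Next, \(za-Z\av a=\tilde za+Z\tilde a\) and \(b_2a-\av{b_2}\av a=\tilde b_2a+\av{b_2}\tilde a\).
So \(F_a\) differs from a function of \(\tau\) alone by a term whose \(\|\cdot\|_1\) norm is
\[
\lesssim ZLR^2W^{1/2}+(Z+R)W^{1/2}\lesssim(Z+R)W^{1/2}.
\]
Finally, \(\partial_\tau\av a=\av{F_a}+\av{\tilde z\tilde a}=O((Z+R)R)\).
The estimates for \(b\) are the same.
\end{proof}

If \(W\) vanishes at some time, then \(V,Q,V_\tau,Q_\tau\) and \(l\) are independent of \(\theta\) at that time, by \eqref{VQ osc} and \eqref{z osc}.
The solution is then PH, by uniqueness for the Cauchy problem.
Hence \(W>0\) for non-PH solutions.

The functions \(a\) and \(b\) travel in opposite directions, so their correlations are time derivatives of small quantities.
For \(m,n\in\{1,2\}\), define \(\alpha_m\) by \(\partial_s\alpha_m=\tilde a_m\) and \(\av{\alpha_m}=0\), and define the corrections
\[
\Lambda_{mn}:=\tfrac12\av{\alpha_m\tilde b_n}.
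\]

\begin{lem}\label{Lambda}
We have \(|\Lambda_{mn}|\lesssim LW\) and
\[
\partial_\tau\Lambda_{mn}=\av{\tilde a_m\tilde b_n}+O\big(L(Z+R)W\big).
\]
\end{lem}

\begin{proof}
The first claim follows from \(\|\alpha_m\|_\infty\lesssim LW^{1/2}\).
By \eqref{ab eq} and \eqref{mean eqs},
\begin{equation}\label{tilde eq}
\partial_\tau\tilde a=\tilde a_s+\tilde F_a-\av{\tilde z\tilde a},\qquad\partial_\tau\tilde b=-\tilde b_s+\tilde F_b-\av{\tilde z\tilde b}.
\end{equation}
Using \eqref{comm}, we get
\[
\partial_s\left(\partial_\tau\alpha_m-\tilde a_m\right)=(\tilde F_a)_m-\av{\tilde z\tilde a_m}+(z-1)\tilde a_m .
\]
By Lemma \ref{basic}, \(\osc(\partial_\tau\alpha_m-\tilde a_m)\lesssim L(Z+R)W^{1/2}\).
Now
\[
2\partial_\tau\Lambda_{mn}=\av{\tilde b_n\,\partial_\tau\alpha_m}+\av{\alpha_m\,\partial_\tau\tilde b_n}+\av{\tilde z\alpha_m\tilde b_n}.
\]
Since \(\av{\tilde b_n}=0\), the first term is \(\av{\tilde a_m\tilde b_n}+O(L(Z+R)W)\).
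So is the second, by \eqref{tilde eq}, \eqref{F osc}, \(\av{\alpha_m}=0\) and an integration by parts.
The third is \(O(ZLW)\).
\end{proof}

\section{The Corrected Energy}\label{corrected}

By \eqref{mean eqs} and \eqref{tilde eq},
\[
4W_\tau=2\Re\av{\tilde a^*F_a+\tilde b^*F_b}+\av{\tilde z(|\tilde a|^2+|\tilde b|^2)}.
\]
The last term is \(O(\epsilon W)\).
In \(F_a\) and \(F_b\) we may replace \(z\) by \(Z\), because \eqref{z osc} gives
\[
|\av{\tilde z\tilde a^*a}|\lesssim ZLRW^{1/2}\cdot W^{1/2}R\le\epsilon W .
\]
Since \(\tilde a^*a=|\tilde a|^2+\tilde a^*\av a\), we have \(\Re\av{-ib_2\tilde a^*a}=\Im\big(\av a\av{\tilde a^*\tilde b_2}\big)\).
Therefore
\begin{equation}\label{W eq}
W_\tau=(1-2Z)W+\sum_{m,n}\kappa_{mn}\av{\tilde a_m\tilde b_n}+O(\epsilon W),
\end{equation}
where the real coefficients \(\kappa_{mn}\) are read off from
\[
\sum_{m,n}\kappa_{mn}\av{\tilde a_m\tilde b_n}=-\tfrac12\Re\av{\tilde a\tilde b}+\tfrac12\Im\left(\av a\av{\tilde a^*\tilde b_2}+\av b\av{\tilde b^*\tilde a_2}\right).
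\]
They are affine functions of the components of \(\av a\) and \(\av b\).
So \(|\kappa_{mn}|\lesssim R\), and \(|\partial_\tau\kappa_{mn}|\lesssim(Z+R)R\) by \eqref{F osc}.

\begin{defn}
The corrected wave energy and the corrected mean velocities are
\[
\hW:=W-\sum_{m,n}\kappa_{mn}\Lambda_{mn},\qquad\mu:=\av{V_\tau}-\Lambda_{22},\qquad\beta:=B\,\Pi^{-1}e^{-\av P}.
\]
\end{defn}

By Lemma \ref{Lambda}, \(|\hW-W|\lesssim LRW\).
We take \(\delta_0\) so small that \(\frac12W\le\hW\le2W\).

\begin{prop}\label{system}
At times when \(\mathcal F\le\delta_0\),
\begin{equation}\label{ode}
\begin{aligned}
\hW_\tau&=\hW\left[1-2Z+O(\epsilon)\right],\\
Z_\tau&=Z\left[\hW+\tfrac12\mu^2+\tfrac12\beta^2-2-Z+O(LR^4)\right],\\
\mu_\tau&=-Z\mu+\beta^2+O(\epsilon R),\\
\beta_\tau&=\beta\left[1-Z-\mu+O(\epsilon)\right].
\end{aligned}
\end{equation}
Furthermore,
\begin{gather}
\av p=\mu+i\beta+O(LR^2),\qquad j=\hW+\tfrac12\mu^2+\tfrac12\beta^2+O(LR^3),\label{pj}\\
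\partial_\tau\av V=\mu+O(\epsilon),\qquad e^{\av P}\partial_\tau\av Q=\beta+O(\epsilon),\label{VQ means}\\
\mu=A\,\Pi^{-1}+\beta e^{\av P}\av Q+O(LR^2).\label{A id}
\end{gather}
\end{prop}

\begin{proof}
The first equation of \eqref{ode} follows from \eqref{W eq} and Lemma \ref{Lambda}.
Indeed, every new error is \(O(L(Z+R)RW)\), and \(L(Z+R)R\le\epsilon\).

By the definition of \(B\), we have \(\beta=\av{e^{\tilde V}p_2}\).
With \eqref{VQ osc} and \(|\Lambda_{22}|\lesssim LR^2\), this gives the first statement of \eqref{pj}.
In particular \(|\mu|+|\beta|\lesssim R\), and the second statement follows from the decomposition of \(j\) in Section \ref{corrections}.
Next,
\[
\partial_\tau\av V=\av{p_1}+\av{\tilde z\tilde V},\qquad e^{\av P}\partial_\tau\av Q=\av{e^{-\tilde V}p_2}+\av{\tilde ze^{\av P}\tilde Q},
\]
so \eqref{VQ means} follows from Lemma \ref{basic}.
Differentiating the definition of \(\beta\), with \(\Pi_\tau=Z\Pi\), now gives the fourth equation of \eqref{ode}.
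The definition of \(A\) reads
\[
A\,\Pi^{-1}=\av{p_1}-\beta e^{\av P}\av Q-\av{e^P\tilde Q\,p_2},
\]
which gives \eqref{A id}.

By \eqref{mean eqs} and \eqref{z osc},
\[
Z_\tau/Z=\av{zJ}/Z-2-Z=j-2-Z+O(LR^4).
\]
With \eqref{pj}, this is the second equation of \eqref{ode}.
Finally, integrating \eqref{V eq} over \(S^1\) yields
\[
\partial_\tau\av{V_\tau}=-Z\av{V_\tau}+\av{a_2b_2}=-Z\av{V_\tau}+\av{p_2}^2-\av{q_2}^2+\av{\tilde a_2\tilde b_2}.
\]
Subtract \(\partial_\tau\Lambda_{22}\) and use \eqref{pj} to obtain the third equation.
\end{proof}

\section{The Lyapunov Function}

Let \(\sigma:=\sgn B\in\{-1,0,1\}\), which is also the sign of \(\beta\).
Without its error terms, the system \eqref{ode} has the fixed point
\[
\hW=W_*:=\tfrac52-\tfrac14\sigma^2,\qquad Z=\tfrac12,\qquad\mu=\mu_*:=\tfrac12\sigma^2,\qquad\beta=\beta_*:=\tfrac12\sigma .
\]
Note that \(W_*+\frac12\mu_*^2+\frac12\beta_*^2=\frac52\) and \(\beta_*^2=\frac12\mu_*\).

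\begin{prop}\label{converge}
For every non-PH solution, \((\hW,Z,\mu,\beta)\to(W_*,\frac12,\mu_*,\beta_*)\) as \(\tau\to\infty\), and \(e^{\tau/2}L\) converges to a positive limit.
\end{prop}

\begin{proof}
By Proposition \ref{integrable}, we have \(\mathcal F\le\delta_0\) from some time on.
Let \(\phi_c(t):=t-c-c\log(t/c)\ge0\) for \(c>0\), and \(\phi_0(t):=t\).
Define
\[
\mathcal L:=\phi_{W_*}(\hW)+2\phi_{1/2}(Z)+\tfrac12(\mu-\mu_*)^2+\tfrac12\phi_{\beta_*^2}(\beta^2).
\]
Then \(\hW+Z+\mu^2+\beta^2\lesssim1+\mathcal L\).
Since \(LR^3\le\delta_0R^2\), \eqref{pj} gives \(R^2\lesssim1+\mathcal L\) if \(\delta_0\) is small.

Put \(u:=Z-\frac12\) and \(v:=\mu-\mu_*\).
The error terms in \eqref{ode} contribute \(O(\epsilon R^2)\) to \(\mathcal L_\tau\); for the second equation, note that \(|u|LR^4\le\epsilon R^2\).
The main terms contribute
\begin{align*}
&-2u(\hW-W_*)+2u\left[\hW-W_*+\tfrac12(\mu^2-\mu_*^2)+\tfrac12(\beta^2-\beta_*^2)-u\right]+v(\beta^2-Z\mu)-(\beta^2-\beta_*^2)(u+v)\\
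&\qquad=-2u^2+uv(\mu+\mu_*)+v(\beta_*^2-Z\mu)\\
&\qquad=-2u^2+\mu_*uv-\tfrac12v^2 .
\end{align*}
(If \(B=0\), then \(\beta=\beta_*=0\) and the last term of the first line is absent.)
Since \(0\le\mu_*\le\frac12\), we conclude that
\[
\mathcal L_\tau\le-u^2-\tfrac14v^2+C\epsilon\,(1+\mathcal L).
\]
As \(\epsilon\) is integrable, \(\mathcal L\) is bounded and \(u^2+v^2\) is integrable.
Hence \(R\) is bounded, and \(\hW\) and \(Z\) are bounded above and away from zero.
All errors in \eqref{ode} are now \(O(L)\), and \(L\to0\).

The functions \(u\) and \(v\) have bounded derivatives, so they tend to zero.
By \eqref{ode}, \(\hW_\tau\) and \(\beta_\tau\) then tend to zero.
Integrating the third equation over \([\tau,\tau+1]\) shows that \(\beta^2\to\frac12\mu_*\), that is, \(\beta\to\beta_*\).
Integrating the second equation over the same interval shows that \(\hW\to W_*\).
Finally,
\[
\partial_\tau\log\left(e^\tau L^2\hW\right)=1+2(Z-1)+1-2Z+O(\epsilon)=O(\epsilon)
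\]
is integrable, which proves the last claim.
\end{proof}

\section{Linearization}\label{linear}

If \(B\ne0\), set
\[
\xi:=\begin{pmatrix}\hW-\frac94\\ Z-\frac12\\ \mu-\frac12\\ |\beta|-\frac12\end{pmatrix},\qquad
\mathcal A:=\begin{pmatrix}0&-\frac92&0&0\\[2pt] \frac12&-\frac12&\frac14&\frac14\\[2pt] 0&-\frac12&-\frac12&1\\[2pt] 0&-\frac12&-\frac12&0\end{pmatrix}.
\]
If \(B=0\), then \(\beta=0\) and \(\mu\) is controlled by \eqref{A id}, so we set
\[
\xi:=\begin{pmatrix}\hW-\frac52\\ Z-\frac12\end{pmatrix},\qquad\mathcal A:=\begin{pmatrix}0&-5\\ \frac12&-\frac12\end{pmatrix}.
\]
The characteristic polynomials are \((\lambda^2+\frac\lambda2)^2+3(\lambda^2+\frac\lambda2)+\frac98\) and \(\lambda^2+\frac\lambda2+\frac52\), respectively.
So the eigenvalues are
\begin{equation}\label{eigen}
-\frac14\pm\frac i4\sqrt{23\pm12\sqrt2}\quad(B\ne0),\qquad\qquad-\frac14\pm\frac i4\sqrt{39}\quad(B=0).
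\end{equation}
They are simple and have real part \(-\frac14\).
We therefore measure \(\xi\) in a norm for which \(|e^{t\mathcal A}\xi|=e^{-t/4}|\xi|\) for all real \(t\).
Let \(\eta:=e^{-\tau\mathcal A}\xi\).
Whenever \(\mathcal F\le\delta_0\), \(j\le4\) and \(|\xi|\le1\), Proposition \ref{system} gives
\begin{equation}\label{eta eq}
|\eta_\tau|=e^{\tau/4}|\xi_\tau-\mathcal A\xi|\le Ce^{\tau/4}\left(|\xi|^2+L+(1-\sigma^2)A^2\Pi^{-2}\right),
\end{equation}
with a universal constant \(C\).

From here until the end of Section \ref{geodesics}, implied constants may depend on the solution.

\begin{prop}\label{rate}
For every non-PH solution there is a vector \(\xi_\infty\) such that
\[
\xi=e^{\tau\mathcal A}\xi_\infty+O(e^{-\tau/2}).
\]
In particular \(|\hW-W_*|+|Z-\frac12|+|\mu-\mu_*|+|\beta-\beta_*|+|j-\frac52|\lesssim e^{-\tau/4}\).
If \(B=0\), then \(|\mu|\lesssim e^{-\tau/2}\).
\end{prop}

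\begin{proof}
By Proposition \ref{converge}, \(\xi\to0\), \(j\to\frac52\), and \(L+\Pi^{-1}\lesssim e^{-\tau/2}\).
So for large \(\tau\), \eqref{eta eq} gives
\[
|\eta_\tau|\lesssim|\xi||\eta|+e^{-\tau/4}.
\]
Since \(\xi\to0\), Gr\"onwall's inequality yields \(|\eta|\lesssim e^{\tau/20}\), that is, \(|\xi|\lesssim e^{-\tau/5}\).
Now \(|\xi|\) is integrable, so a second application shows that \(\eta\) is bounded.
Then \(|\eta_\tau|\lesssim e^{-\tau/4}\), and \(\eta=\xi_\infty+O(e^{-\tau/4})\).
The remaining claims follow from \eqref{pj} and \eqref{A id}.
\end{proof}

\section{Asymptotic Behavior}

For a non-PH solution we now know that \(\epsilon\) and \(L\) are comparable to \(e^{-\tau/2}\), and that \(z=\frac12+O(e^{-\tau/4})\).
Before stating the main theorem, we turn the bounds on means into pointwise bounds.
Let \(\partial:=L\partial_s=\Pi e^{-\rho}\partial_\theta\).
By \eqref{comm} and \eqref{mean eqs}, \([D_\pm,\partial]=-\tilde z\,\partial\).

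\begin{lem}\label{pointwise}
For every non-PH solution and every \(k\ge0\), the functions \(\partial^ka\) and \(\partial^kb\) are bounded on \([\tau_0,\infty)\times S^1\), and \(\partial^k\tilde z=O(L)\).
\end{lem}

\begin{proof}
Let \(\nu:=\mu+i\beta\) and \(\chi:=\tilde V+ie^{\av P}\tilde Q\).
By \eqref{VQ osc} and \eqref{VQ means},
\begin{equation}\label{chi eq}
\chi=O(L),\qquad D_-\chi=b-\nu+O\big(L(1+|b|)\big).
\end{equation}
The last two equations of \eqref{ode} read \(\nu_\tau=(\frac12-Z-i\beta)\nu-\frac12\nu^*+O(L)\).
Subtracting this from \eqref{ab eq}, we get
\[
D_-(a-\nu)=(\tfrac12-z-ib_2)(a-\nu)-i(b_2-\beta)\nu-\tfrac12(b-\nu)^*+O(L).
\]
Hence \(f:=a-\nu+\frac12\chi^*+i\nu\chi_2\) satisfies
\begin{equation}\label{f eq}
D_-f=(\tfrac12-z-ib_2)f+O\big(L(1+|b|)\big).
\end{equation}
The function \(f':=b-\nu+\frac12\chi^*+i\nu\chi_2\) satisfies the analogous equation along \(D_+\).
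The imaginary coefficient does not affect \(|f|\).
Integrating along characteristics, we see that \(M:=\|f\|_\infty+\|f'\|_\infty\) obeys
\[
M(\tau)\le C+C\int_{\tau_0}^\tau e^{-t/4}\big(1+M(t)\big)\,dt .
\]
So \(M\) is bounded, and this is the case \(k=0\).

Suppose now that \(k\geq1\), and that \(\partial^na\) and \(\partial^nb\) are bounded for \(n<k\).
Since \(\partial l=\frac14L(|a|^2-|b|^2)\), we have \(\partial^n\tilde z=O(L)\) for \(n\le k\).
Commuting \eqref{ab eq} with \(\partial\), we find that \(D_-\partial^na\) and \(D_+\partial^nb\) are bounded for \(n<k\), and that
\[
D_-\partial^ka=(\tfrac12-z-ib_2)\partial^ka-\tfrac12\partial^kb^*-i\sum_{n=1}^k\binom kn\partial^nb_2\,\partial^{k-n}a+O\big(L(1+|\partial^ka|)\big).
\]
Because \(\partial=\frac12L(D_+-D_-)\) and \(L_\tau=O(L)\),
\[
\partial^nb=-\tfrac12D_-\left(L\,\partial^{n-1}b\right)+O(L)\qquad(1\le n\le k).
\]
Therefore
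\[
f_k:=\partial^ka-\frac L4\partial^{k-1}b^*-\frac{iL}2\sum_{n=1}^k\binom kn\partial^{n-1}b_2\,\partial^{k-n}a=\partial^ka+O(L)
\]
satisfies \(D_-f_k=(\frac12-z-ib_2)f_k+O(L(1+|f_k|))\).
By Gr\"onwall's inequality it is bounded.
The argument for \(b\) is the same.
\end{proof}

For comparison with \cite{BIL}, we state the theorem in terms of \(\Pi\) and the quantities
\[
E:=\int_{S^1}e^{\rho-2\tau}J\,d\theta=e^{-2\tau}\Pi j,\qquad Y:=\int_{S^1}e^{l+\rho+2\tau}\,d\theta=e^{2\tau}\Pi Z .
\]

\begin{thm}\label{main}
Consider any smooth \(T^2\)-symmetric vacuum Einstein Flow on \(T^3\) which is neither Gowdy nor pseudo-homogeneous, and let \(\sigma=\sgn B\).
There are constants \(C_\infty>0\) and \(V_\infty\in\mathbb R\), and a smooth function \(\rho_\infty\colon S^1\to\mathbb R\), such that the following hold on \([\tau_0,\infty)\times S^1\):
\begin{align}
\left|e^{-\tau/2}\Pi-\tfrac2{\sqrt{10}}C_\infty\right|+\left|e^{-5\tau/2}Y-\tfrac1{\sqrt{10}}C_\infty\right|+\left|e^{3\tau/2}E-\tfrac{\sqrt{10}}2C_\infty\right|&\lesssim e^{-\tau/4},\label{t1}\\
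\left|e^\tau\Pi E-C_\infty^2\right|+\left|e^l-\tfrac12\right|&\lesssim e^{-\tau/4},\label{t2}\\
|l-\av l|+|V-\av V|+\left|e^{V-\tau}(Q-\av Q)\right|+\left|\Pi^{-1}e^\rho-e^{\rho_\infty}\right|&\lesssim e^{-\tau/2},\label{t3}\\
\text{if }B=0,\qquad|V-V_\infty|+\left|e^{V-\tau}Q\right|&\lesssim e^{-\tau/2},\label{t4}\\
\text{if }B\ne0,\qquad\left|V-\tfrac\tau2-V_\infty\right|+\left|e^{V-\tau}Q-\sigma\right|&\lesssim e^{-\tau/4}.\label{t5}
\end{align}
Moreover, let \(\vartheta_\infty(\theta):=\int_0^\theta e^{\rho_\infty}\) and \(\varphi(\tau):=\int_{\tau_0}^\tau L^{-1}\).
There are smooth functions \(\mathfrak a,\mathfrak b\colon\mathbb R/\mathbb Z\to\mathbb C\), each with integral zero and with \(\int|\mathfrak a|^2=\int|\mathfrak b|^2=5-\frac12\sigma^2\), such that
\begin{equation}\label{t6}
\begin{aligned}
a&=\tfrac12(\sigma^2+i\sigma)+e^{-i\sigma\tau/2}\,\mathfrak a(\vartheta_\infty+\varphi)+O(e^{-\tau/4}),\\
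b&=\tfrac12(\sigma^2+i\sigma)+e^{-i\sigma\tau/2}\,\mathfrak b(\vartheta_\infty-\varphi)+O(e^{-\tau/4}).
\end{aligned}
\end{equation}
\end{thm}

\begin{proof}
By Proposition \ref{rate}, \(\partial_\tau\log(e^{-\tau/2}\Pi)=Z-\frac12=O(e^{-\tau/4})\).
So \(e^{-\tau/2}\Pi\) converges at this rate to a positive number, which we call \(2C_\infty/\sqrt{10}\).
The estimates on \(j\) and \(Z\) in Proposition \ref{rate}, together with \eqref{z osc}, give \eqref{t1} and \eqref{t2}.

The first three terms in \eqref{t3} are bounded by Lemma \ref{basic}.
The function \(\varrho:=\rho-\log\Pi\) satisfies \(\varrho_\tau=\tilde z=O(e^{-\tau/2})\), which defines \(\rho_\infty\) and bounds the fourth term.
Since \(\partial_\theta=e^\varrho\partial\), the function \(\partial_\theta^k\varrho_\tau\) is a linear combination of the \(\partial^n\tilde z\) with \(n\le k\).
The coefficients are polynomials in \(e^\varrho\) and in the \(\theta\)-derivatives of \(\varrho\) of order less than \(k\).
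By Lemma \ref{pointwise} and induction on \(k\), \(\partial_\theta^k\varrho_\tau=O(L)\).
Thus \(\rho_\infty\) is smooth.

The estimates for \(V\) in \eqref{t4} and \eqref{t5} follow by integrating \eqref{VQ means} and using Proposition \ref{rate}.
If \(B=0\), then \(e^{-\av P}\) is comparable to \(e^\tau\), so \eqref{VQ means} gives \(\av Q=O(e^{\tau/2})\).
If \(B\ne0\), then \eqref{A id} gives \(e^{\av P}\av Q=\mu/\beta+O(e^{-\tau/2})=\sigma+O(e^{-\tau/4})\).
With \eqref{t3}, this proves \eqref{t4} and \eqref{t5}.

It remains to prove \eqref{t6}.
Let \(\vartheta:=\Pi^{-1}\int_0^\theta e^\rho\).
Then \(\partial\vartheta=1\) and \(\vartheta_\tau=O(L)\).
Hence \(D_-(\vartheta+\varphi)=O(L)\) and \(\vartheta=\vartheta_\infty+O(e^{-\tau/2})\).
With \(f\) as in \eqref{f eq}, define \(\hat f\) on \([\tau_0,\infty)\times\mathbb R/\mathbb Z\) by
\[
\hat f(\tau,\vartheta+\varphi):=e^{i\sigma\tau/2+i\chi_2}f .
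\]
We have \(\partial\chi=L(q_1+ie^{-\tilde V}q_2)\).
So by Lemma \ref{pointwise}, all derivatives of \(\hat f\) in its second argument are bounded.
By \eqref{chi eq} and \eqref{f eq},
\[
D_-\left(e^{i\sigma\tau/2+i\chi_2}f\right)=\left[\tfrac12-z-i(\beta-\beta_*)\right]e^{i\sigma\tau/2+i\chi_2}f+O(L)=O(e^{-\tau/4}).
\]
Thus \(\partial_\tau\hat f=O(e^{-\tau/4})\), and \(\hat f\) converges at this rate to a smooth function \(\mathfrak a\).
Since \(f=a-\mu_*-i\beta_*+O(e^{-\tau/4})\) and \(\chi=O(L)\), the expansion of \(a\) follows.
That of \(b\) is symmetric.
Finally, \(\av{\,\cdot\,}\) is the integral against \(d\vartheta\).
The stated integrals of \(\mathfrak a\) and \(\mathfrak b\) therefore follow from three facts: \(\av a\) and \(\av b\) tend to \(\mu_*+i\beta_*\), \(W\to W_*\), and \(\av{|a|^2-|b|^2}=4\av{l_s}=0\).
\end{proof}

\begin{rem}
Theorem \ref{main} contains the main theorem of \cite{BIL}.
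The corrected energy of that paper is
\[
\Pi E+\tfrac12e^{-2\tau}\Pi^2\Big\langle V_\tau\Big(V-\int_{S^1}V\,d\theta-1\Big)\Big\rangle .
\]
When \(B=0\), this equals \(\Pi E\,(1+O(e^{-\tau/2}))\), by \eqref{pj}, \eqref{t3} and Proposition \ref{rate}.
So the estimates stated there in terms of the corrected energy follow from \eqref{t1} and \eqref{t2}.
\end{rem}

\section{Geodesic Completeness}\label{geodesics}

Write \(\Omega^2:=e^{\widehat l-V+4\tau}\).
Consider an affinely parametrized, future directed causal geodesic with momentum covector \(k\) and \(g^{-1}(k,k)=-m^2\).
The components \(k_x\) and \(k_y\) are constant.
Put \(h:=-k_\tau>0\) and
\begin{gather*}
h_1:=e^{\tau-\rho}(k_\theta-Gk_x-Hk_y),\qquad u_1:=e^{-V/2}k_x,\qquad u_2:=e^{V/2-\tau}(k_y-Qk_x),\\
U:=m^2+u_1^2+u_2^2 .
\end{gather*}
By \eqref{metric}, \(g^{-1}(k,k)+m^2=\Omega^{-2}(-h^2+h_1^2+\Omega^2U)\).
Hamilton's equations therefore give
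\begin{equation}\label{ham}
h^2=h_1^2+\Omega^2U,\qquad\dot\tau=\Omega^{-2}h,\qquad\frac{d}{d\tau}h^2=\partial_\tau\left(h_1^2+\Omega^2U\right).
\end{equation}
Here the dot is the affine derivative, and \(\partial_\tau\) is taken at fixed \(\theta\) and \(k\).
With \(r^2:=P_\tau^2+p_2^2\), equations \eqref{l eq} and \eqref{twist eq} give
\begin{gather}
\partial_\tau h_1=(1-z)h_1-\sgn(K)\sqrt{2z}\,\Omega u_2,\qquad\partial_\tau\log\Omega^2=J-V_\tau+2-z,\label{geo1}\\
\partial_\tau U=-(u_1^2+u_2^2)+P_\tau(u_2^2-u_1^2)-2p_2u_1u_2\le(r-1)(u_1^2+u_2^2).\label{geo2}
\end{gather}

\begin{lem}\label{geo lemma}
For every solution, PH or not, and every geodesic as above, there is a constant \(C\) such that
\[
J+z\le C,\qquad U\le C\Omega^2,\qquad\Omega^2(\tau',\theta')\le Ce^{-\frac32(\tau-\tau')}\,\Omega^2(\tau,\theta)
\]
for all \(\tau\ge\tau'\ge\tau_0\) and all \(\theta,\theta'\).
\end{lem}

\begin{proof}
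Suppose first that the solution is not PH.
By Theorem \ref{main}, \(J\) and \(z\) are bounded, and \(\Omega^2\) is comparable to \(e^{(4-\mu_*)\tau}\), where \(4-\mu_*\ge\frac72\).
Also \(u_1\) and \(u_2=e^{V/2-\tau}k_y-e^{-V/2}(e^PQ)k_x\) are bounded.
All three claims follow.

For a PH solution, \eqref{s eqs} reduces to
\[
\partial_\tau P_\tau=-z(P_\tau+1)+p_2^2,\qquad\partial_\tau p_2=-(z+P_\tau)p_2,\qquad z_\tau=z\left(\tfrac12r^2+P_\tau-\tfrac32-z\right).
\]
So \(\mathcal K:=\frac12r^2+z+\frac32\) satisfies \(\mathcal K_\tau=-z\mathcal K\) (cf.\ \cite{R15}).
Hence \(r\), \(z\) and \(J\) are bounded.
Since \(\mathcal K\ge\frac32\), we also have \(\int_{\tau_0}^\infty z\,d\tau<\infty\).
By \eqref{geo1} and \eqref{geo2},
\[
\partial_\tau\log\Omega^2=\tfrac12r^2+\tfrac32-z,\qquad\partial_\tau U\le\tfrac12r^2U .
\]
As \(\Omega\) and \(U\) depend only on \(\tau\), the remaining claims follow by integration.
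\end{proof}

\begin{thm}\label{complete}
The maximal globally hyperbolic development of any smooth non-Gowdy \(T^2\)-symmetric vacuum data on \(T^3\) is causally geodesically complete in the expanding direction.
\end{thm}

\begin{proof}
The level sets of \(\tau\) are Cauchy surfaces, so \(\tau\to\infty\) along every future inextendible causal geodesic.
It suffices to show that \(\dot\tau\) is bounded for \(\tau\ge\tau_1\), where \(\tau_1\ge\tau_0\) is a value attained on the geodesic.
By \eqref{ham}, \eqref{geo1}, \eqref{geo2} and Lemma \ref{geo lemma},
\[
\frac d{d\tau}h^2\le2h_1^2+C|h_1|\,\Omega U^{1/2}+C\Omega^2U\le\tfrac52h^2+C\Omega^4 .
\]
Integrate along the geodesic and use the last inequality of Lemma \ref{geo lemma}:
\[
h^2(\tau)\le C\Omega^4(\tau)\left(e^{(\frac52-3)(\tau-\tau_1)}+\int_{\tau_1}^\tau e^{(\frac52-3)(\tau-\tau')}\,d\tau'\right)\le C\Omega^4(\tau).
\]
Thus \(\dot\tau=\Omega^{-2}h\) is bounded.
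\end{proof}

\section{Comparison with the Numerical Evidence}

The simulations of \cite{BIL} show three features: a spiral sink for the means, a limiting slope of \(V\) which depends on whether \(B\) vanishes, and a persistent exchange of energy when \(B\ne0\).
The first two are accounted for by \eqref{eigen}, \eqref{t4} and \eqref{t5}.
For the third, let
\[
E_V:=e^{-\tau/2}\Pi\av{V_\tau^2+V_s^2},\qquad E_Q:=e^{-\tau/2}\Pi\av{e^{2P}(Q_\tau^2+Q_s^2)}
\]
be the energies plotted there.
Their sum converges by \eqref{t1}.
Since \(\Re(\sigma^2+i\sigma)^2=0\), \eqref{t6} gives
\[
\frac{E_V-E_Q}{E_V+E_Q}=\frac{\Re\av{a^2+b^2}}{4j}=\frac1{10}\Re\left(e^{-i\sigma\tau}\int_0^1\left(\mathfrak a^2+\mathfrak b^2\right)\right)+O(e^{-\tau/4}).
\]
So both energies converge if \(B=0\).
If \(B\ne0\), they oscillate without decay, with asymptotic period \(2\pi\) in \(\tau\), unless the integral vanishes.

The simulations also suggested that \(V-\frac\tau2\) converges at the rate \(e^{-\tau/2}\) when \(B\ne0\).
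This is not true in general: the rate in Theorem \ref{main} is the correct one.

\begin{prop}\label{sharp}
Each of the classes \(B>0\), \(B<0\) and \(B=0\) contains a nonempty, relatively open set of initial data for which
\[
\limsup_{\tau\to\infty}e^{\tau/4}\left|e^l-\tfrac12\right|>0,\qquad\text{and, if }B\ne0,\qquad\limsup_{\tau\to\infty}e^{\tau/4}\left|V-\tfrac\tau2-V_\infty\right|>0 .
\]
\end{prop}

\begin{proof}
Constants in this proof are universal unless they describe the limit \(\tau\to\infty\) of a fixed solution.
For small \(\delta>0\), consider data at \(\tau=0\) in the given class such that
\[
\delta<|\xi|<2\delta,\qquad L<\delta^2,\qquad j<3,\qquad(1-\sigma^2)|A|<\delta\,\Pi .
\]
These conditions are open.
They are satisfied by
\[
V=Q=0,\qquad V_\tau=\mu_*+2W_*^{1/2}\cos2\pi\theta,\qquad Q_\tau=\beta_*,
\]
with \(\rho\) a sufficiently negative constant and \(e^l-\frac12\) a suitable constant of order \(\delta\).
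These data also satisfy the constraint \eqref{constraint}.

Consider the maximal interval \([0,T)\) on which \(|\eta|<4\delta\) and \(j<4\).
There \(|Z-\frac12|\le C\delta e^{-\tau/4}\).
For small \(\delta\), this gives \(L\le2\delta^2e^{-\tau/2}\) and \(\Pi\ge\frac12\Pi(0)e^{\tau/2}\), and hence \(\mathcal F\le\delta_0\).
By \eqref{pj}, \eqref{A id} and \eqref{eta eq},
\[
\left|j-\tfrac52\right|\le C\delta,\qquad|\eta_\tau|\le C\delta^2e^{-\tau/4}.
\]
So \(T=\infty\) and \(|\xi_\infty-\xi(0)|\le C\delta^2\).
Thus \(\xi_\infty\ne0\) if \(\delta\) is small.

By Proposition \ref{rate}, \eqref{z osc}, \eqref{VQ means} and \eqref{t3}, the function \(e^l-\frac12\) is the second component of \(e^{\tau\mathcal A}\xi_\infty\), up to \(O(e^{-\tau/2})\).
If \(B\ne0\), then \(V-\frac\tau2-V_\infty\) is the third component of \(\mathcal A^{-1}e^{\tau\mathcal A}\xi_\infty\), up to the same error.
These components are nonzero on every eigenvector of \(\mathcal A\).
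For \(B=0\) this is immediate.
For \(B\neq0\), an eigenvector with vanishing second component would have eigenvalue \(0\) or \(-\frac32\), and one with vanishing third component would have eigenvalue \(0\) or \(-1\).
Both are excluded by \eqref{eigen}.
So each component is \(e^{-\tau/4}\) times a nonzero trigonometric sum with distinct frequencies, and such a sum does not tend to zero.
\end{proof}

We expect that \(\xi_\infty\ne0\) for a dense set of data, but we do not prove this.

\appendix
\section{Concordance of Notations}

The variables \(\tau,V,Q,\rho,l,J,\Pi,E,Y,A,B\) are those of \cite{BIL}, and the normalization of \(K\) is that of \cite{BILnum}.
The other correspondences are listed below.
In each column, the symbols have the meaning they have in the paper named at its top.
\[
\renewcommand{\arraystretch}{1.4}
\begin{array}{c|c|c}
\text{this paper}&\text{\cite{R15}}&\text{\cite{LS}}\\\hline
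\tau&\log t&\log R\\
V&P+\log t&2U\\
e^\rho&\alpha^{-1/2}&a^{-1}\\
z=e^l&\frac12K^2t^{-3/2}e^{P+\lambda/2}&\frac12K^2R^{-2}e^{2\eta}
\end{array}
\]

\end{document}
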